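\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Aloc}{\mathfrak{A}_{\rm loc}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\SP}[2]{\langle #1\,|\,#2\rangle}

\begin{document}

\title[Mixing of qubit circuits]{Mixing of magnetization-conserving qubit circuits for arbitrary non-diagonal gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An infinite brickwork circuit built from one magnetization-conserving two-qubit gate is shown to be mixing, at every magnetization density strictly between the two extremes, unless the gate is diagonal. Apart from a simple eigenvalue, the Floquet operator has purely absolutely continuous spectrum.
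\end{abstract}

\maketitle

\section{Introduction and main result}

Place a qubit $\CC^2$, with basis $\up,\dn$, at each site of $\ZZ$. Let $\Aloc$ be the algebra of finitely supported observables and $\A$ its norm closure. A \emph{gate} is a unitary $g$ on $\CC^2\otimes\CC^2$ which commutes with $\sigma^z\otimes 1+1\otimes\sigma^z$. Writing $g_j$ for $g$ acting on the sites $j,j+1$, and $\Ad g\,(A)=gAg^*$, one period of the brickwork circuit is the automorphism
\begin{equation}
\alpha=\alpha_{\rm odd}\circ\alpha_{\rm even},\qquad
\alpha_{\rm even}=\prod_{k\in\ZZ}\Ad g_{2k},\qquad
\alpha_{\rm odd}=\prod_{k\in\ZZ}\Ad g_{2k+1}
\end{equation}
of $\A$. (The Heisenberg evolution is $\alpha^{-1}$. Our results hold in both time directions.) The equilibrium states associated with the conserved magnetization are the product states
\begin{equation}
\omega=\bigotimes_{j\in\ZZ}\rho,\qquad \rho=\begin{pmatrix}p&0\\0&q\end{pmatrix},\qquad 0<p<1,\quad q=1-p.
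\end{equation}
The value $p=1/2$ gives the infinite temperature state.

These circuits include the Trotterization of the XXZ chain. They go back to the light-cone lattice of Destri and de Vega \cite{DdV}, and were introduced as integrable Floquet systems in \cite{GP,VZP,LZP}. \v Znidari\v c, Duh and Zadnik \cite{ZDZ} showed that every gate as above gives a Yang--Baxter integrable circuit. Integrability provides conserved quantities, but it has not settled whether a local disturbance of $\omega$ dies out.

The answer is known in the solvable situations. For dual-unitary gates, Bertini, Kos and Prosen \cite{BKP} compute the correlations of one-site observables exactly; see \cite{YWK} for generalizations. Free fermion dynamics reduces to a one-particle problem, as in Araki's analysis of the XY chain \cite{Ar}. For the remaining gates, which form a set of full measure, correlations have been expressed through commuting transfer matrices \cite{CHL}. To our knowledge, it has not been proved for them even that the truncated autocorrelation of $\sigma^z_0$ vanishes on time average. General arguments for lattice systems give ergodicity along almost every space-time ray \cite{AD}, which leaves out any prescribed ray, such as the time axis. Nor is decay automatic: the easy-axis circuits with an open end have a conserved operator localized at that end \cite{VYPM}.

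\medskip

Let $(\HH,\Omega)$ be the GNS space and vector of $\omega$, and let $\M$ be the von Neumann algebra generated by $\A$ on $\HH$. The vector $\Omega$ is cyclic and separating for $\M$. Since $\omega\circ\alpha=\omega$, the map $\alpha$ extends to $\M$, and
\begin{equation}
UA\Omega=\alpha(A)\Omega,\qquad A\in\M,
\end{equation}
defines a unitary $U$, the \emph{Floquet operator}. If $g$ is diagonal, then $U$ fixes every vector $\sigma^z_j\Omega$. This turns out to be the only obstruction.

\begin{thm}\label{main}
Let $g$ be any gate which is not diagonal, and let $0<p<1$. Then the spectrum of $U$ is the whole unit circle, and the following holds.

{\rm\bf(a)} The only eigenvalue of $U$ is $1$. It is simple, with eigenvector $\Omega$.

{\rm\bf(b)} The restriction of $U$ to $\Omega^\perp$ has purely absolutely continuous spectrum.
\end{thm}

By the Riemann--Lebesgue lemma, $U^t$ then converges weakly to $|\Omega\rangle\langle\Omega|$. For $C$ in the commutant of $\M$ we have $\SP{C\Omega}{\alpha^t(A)C\Omega}=\SP{C^*C\Omega}{U^tA\Omega}$, and the vectors $C\Omega$ are dense. This gives the following consequence.

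\begin{cor}[Mixing and return to equilibrium]
Let $g$ be a non-diagonal gate. For all $A,A'\in\M$ and every normal state $\phi$ of $\M$,
$$
\lim_{t\to\pm\infty}\omega\big(A'\alpha^t(A)\big)=\omega(A')\omega(A),\qquad
\lim_{t\to\pm\infty}\phi\big(\alpha^t(A)\big)=\omega(A).
$$
\end{cor}

\emph{Remarks.} 1. Every state obtained from $\omega$ by a local operation is normal. There is no conflict with integrability, since the extensive conserved quantities do not belong to $\M$.

2. The proof yields a dense set of centered local observables whose correlations with every local observable are $O(1/|t|)$; see \eqref{decay}. We do not obtain a rate for a general observable.

3. Both layers must use the same gate. Circuits with two different gates are in general not integrable \cite{ZDZ}, and we say nothing about them.

\bigskip

{\bf Outline of the strategy.} In Section \ref{gauge} we remove all but two parameters of $g$ by a unitary transformation. The resulting gate is dual-unitary, which is an elementary case, or it is a value of the six-vertex $R$-matrix.

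The spectral analysis uses the conjugate operator method \cite{Mo}. Our conjugate operator is a lattice boost $B$. The boost and the local charges of these circuits are those of Vanicat, Zadnik and Prosen \cite{VZP}; we derive the identities we need in Section \ref{conj}. One has $\alpha(B)=B-K$, where $K$ is a three-site Hamiltonian conserved by $\alpha$. Let $\K$ be the generator on $\HH$ of the dynamics of $K$. A commutator which commutes with the evolution forces absolute continuity off its kernel. This mechanism is the one in the criteria of Tiedra de Aldecoa \cite{Ti}, and in Section \ref{ac} it gives absolute continuity of $U$ on $(\ker\K)^\perp$.

The main difficulty is to show that $\ker\K=\CC\Omega$. This is an ergodic theorem for the interacting Hamiltonian $K$, and it is proved in Section \ref{kernel}, without using the boost. We insert into the chain a four-dimensional \emph{probe}, which can be moved from bond to bond by local unitaries. It depends on a parameter $v\in(0,\eta/2]$. For $v$ slightly below $\eta/2$ it is irreducible, while at $v=\eta/2$ it splits into a singlet, which does not interact with the chain, and a triplet. The splitting is the fusion of \cite{KRS}, and the probe is made unitary by a positive form built from the $R$-matrix, as in \cite{MTV}.

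A conserved observable can be carried to the probe from the left or from the right, by limits like those in the scattering theory of Markov chains \cite{KM}. We pair the squared difference of the two results with a current, obtained, as in Pozsgay's construction \cite{Po}, by differentiating with respect to an inserted rapidity. The pairing is continuous in $v$. For $v<\eta/2$ it sees the mean current of the whole probe, and at $v=\eta/2$ that of the triplet. These two numbers differ, so the difference of the two results vanishes (Proposition \ref{transp}). This comparison is the new step. It implies that the observable commutes with the passage of the probe, and we show that only multiples of the identity do.

\section{Unitary transformation}\label{gauge}

Put $r(x)=e^{ix\sigma^z}$ and, for a real sequence $(x_j)$, let $\Theta[x_j]=\prod_j\Ad r(x_j)_j$. These automorphisms preserve $\omega$. An observable has \emph{charge} $n\in\ZZ$ if $\Theta[x](A)=e^{2inx}A$ for all constants $x$, and it is \emph{neutral} if $n=0$. A neutral local operator $N$ commutes with the tensor powers of $\rho$, so $\omega(NA)=\omega(AN)$ for all $A$. In particular $\omega$ is a trace on the algebra $\M_0$ of neutral elements of $\M$.

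We write $\|A\|_2=\|A\Omega\|$, and denote by $E_I$ the partial expectation in $\omega$ over the sites outside $I$. It acts on $\HH$ as an orthogonal projection, and $E_I\to1$ as $I\uparrow\ZZ$. The shift by two sites is called $\Sigma$. As $\omega$ is a product state,
\begin{equation}\label{cluster}
\lim_{n\to\infty}\omega\big(A'\Sigma^n(A)\big)=\omega(A')\omega(A),\qquad A,A'\in\M.
\end{equation}

A phase and a factor $r(\kappa)\otimes r(\kappa)$ make the two corner entries of $g$ equal to one. Using Euler angles for the middle block we get, up to a phase,
$$
g=\big(r(\kappa+x)\otimes r(\kappa-x)\big)\,g_{\vartheta,\varphi}\,\big(r(y)\otimes r(-y)\big),
$$
where $0\le\vartheta\le\pi/2$, $|\varphi|\le\pi/2$ and
\begin{equation}
g_{\vartheta,\varphi}=\begin{pmatrix}1&0&0&0\\0&e^{-i\varphi}\cos\vartheta&ie^{-i\varphi}\sin\vartheta&0\\0&ie^{-i\varphi}\sin\vartheta&e^{-i\varphi}\cos\vartheta&0\\0&0&0&1\end{pmatrix}.
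\end{equation}
The gate is diagonal exactly when $\vartheta=0$. Replacing $g$ by its complex conjugate reverses the sign of $\varphi$ and changes $U$ by an antiunitary equivalence. We may therefore take $\varphi\ge0$.

Let $\alpha^0=\alpha^0_{\rm odd}\alpha^0_{\rm even}$ be the circuit of $g_{\vartheta,\varphi}$, let $\zeta(x)=\Theta[(-1)^jx]$ and $d=y-x$. Constant rotations commute with both layers, so
$$
\alpha=\Theta[2\kappa]\,\zeta(-y)\,\big(\zeta(d)\,\alpha^0_{\rm odd}\,\zeta(-d)\big)\,\alpha^0_{\rm even}\,\zeta(y).
$$
The rotation $\Theta_1=\Theta[2d\lfloor j/2\rfloor]$ is constant on each even bond. On each odd bond it differs from $\zeta(d)$ by a constant rotation. Hence
\begin{equation}\label{equiv}
\alpha=\Theta[2\kappa]\circ\Theta_2\,\alpha^0\,\Theta_2^{-1},\qquad\Theta_2=\zeta(-y)\Theta_1.
\end{equation}
On each charge sector of $\HH$, the Floquet operators of $\alpha$ and $\alpha^0$ are thus unitarily equivalent up to a phase, and this phase is $1$ on the neutral sector. Parts (a) and (b) of Theorem \ref{main} follow from the next statement.

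\begin{thm}\label{reduced}
Let $g=g_{\vartheta,\varphi}$ with $0<\vartheta\le\pi/2$ and $0\le\varphi\le\pi/2$. Then $U$ has purely absolutely continuous spectrum on $\Omega^\perp$.
\end{thm}

\begin{proof}[Proof for $\vartheta=\pi/2$]
Here $g$ is the swap $P$ times a diagonal matrix. Put $z_j=\sigma^z_j-(p-q)$ and $j'=j+2(-1)^j$. Then $\alpha(z_j)=z_{j'}$, and $\alpha(\sigma^\pm_j)$ is $\sigma^\pm_{j'}$ times a diagonal unitary. Finite products of the $z_j,\sigma^+_j,\sigma^-_j$, at distinct sites, give an orthogonal basis of $\HH$. Group the basis vectors which contain some $\sigma^\pm$ according to the positions and signs of these factors, and let each other basis vector form its own group. Then $U$ permutes the spans of the groups. Every orbit except that of $\CC\Omega$ is infinite, so $U$ is a direct sum of bilateral shifts on $\Omega^\perp$.
\end{proof}

From now on $0<\vartheta<\pi/2$. Set $\Delta=\sin\varphi/\sin\vartheta\ge0$, and define a function $s$ and numbers $\eta,\tau>0$ by
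$$
\begin{array}{llll}
\Delta>1:&s(x)=\sinh x,&\cosh\eta=\Delta,&\sin\tau=\sinh\eta\tan\vartheta,\quad\tau\le\pi/2,\\
\Delta=1:&s(x)=x,&\eta=1,&\tau=\tan\vartheta,\\
\Delta<1:&s(x)=\sin x,&\cos\eta=\Delta,\ \ \eta\le\pi/2,\ &\sinh\tau=\sin\eta\tan\vartheta.
\end{array}
$$
In the first line $1-\sinh^2\eta\tan^2\vartheta=\cos^2\varphi/\cos^2\vartheta$, so $\tau$ exists. In all three cases $s(i\tau)=i\,s(\eta)\tan\vartheta$ and $s(\eta+i\tau)=s(\eta)e^{i\varphi}/\cos\vartheta$. The six-vertex $R$-matrix is
\begin{equation}
R(\lambda)=\begin{pmatrix}1&0&0&0\\0&b&c&0\\0&c&b&0\\0&0&0&1\end{pmatrix},\qquad
b(\lambda)=\frac{s(i\lambda)}{s(\eta+i\lambda)},\quad c(\lambda)=\frac{s(\eta)}{s(\eta+i\lambda)}.
\end{equation}
With $\check R=PR$ we have $g_{\vartheta,\varphi}=\check R(\tau)$, as in \cite{LZP,ZDZ}.

The matrix $R$ is holomorphic for $|{\rm Im}\,\lambda|<\eta$. It commutes with $P$ and with $\sigma^x\otimes\sigma^x$, and $R(0)=P$. From the identity
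\begin{equation}\label{sid}
s(x+y)s(x-y)=s(x)^2-s(y)^2
\end{equation}
we get $R(\lambda)^{-1}=R(-\lambda)=R(\bar\lambda)^*$, so $R$ is unitary on the real axis. Finally, $R$ solves the Yang--Baxter equation \cite{Ba},
\begin{equation}\label{ybe}
R_{12}(\lambda-\mu)R_{13}(\lambda)R_{23}(\mu)=R_{23}(\mu)R_{13}(\lambda)R_{12}(\lambda-\mu).
\end{equation}

\section{Proofs: Conserved observables}\label{kernel}

\subsection{Conjugate operator}\label{conj}

Think of the qubit $j$ as a line with rapidity $\xi_j$, where $\xi_j=\tau$ for even $j$ and $\xi_j=0$ for odd $j$. We allow one further line, with space $V=\CC^2\otimes\CC^2$ and real rapidity $u$. It is described by a \emph{probe}, by which we mean a function $L(\lambda)$ with values in the operators on $\CC^2\otimes V$, holomorphic near the real axis and unitary on it, which conserves the magnetization of the three qubits and satisfies
\begin{equation}\label{rll}
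R_{jk}(\lambda-\mu)L_j(\lambda)L_k(\mu)=L_k(\mu)L_j(\lambda)R_{jk}(\lambda-\mu).
\end{equation}
Here $L_j$ acts on the qubit $j$ and on $V$. For a qubit line $\ell$ and another line $n$, put
$$
S_{\ell n}(x)=\begin{cases}R_{\ell n}(\xi_\ell-\xi_n+x),&\text{$n$ a qubit},\\ L_\ell(\xi_\ell-u+x),&\text{$n$ the probe}.\end{cases}
$$

Let $w$ be an arrangement of the lines in a row, in which the even lines keep their natural order, and so do the odd lines. Let $n_1,\dots,n_r=\ell+2$ be the lines that follow $\ell$ in $w$, up to and including $\ell+2$. We define
\begin{equation}\label{kdef}
k_\ell(w)=-i\,Q_\ell(0)^{-1}Q_\ell'(0),\qquad Q_\ell(x)=S_{\ell n_r}(x)\cdots S_{\ell n_1}(x).
\end{equation}
This operator is local, neutral and self-adjoint.

\begin{lem}\label{cross}
Suppose that in $w$ the qubit line $\ell$ is immediately followed by $n$, which is the probe or a qubit of the other parity. Let $\tilde w$ be obtained by exchanging the two, and put $S=S_{\ell n}(0)$, $\iota=-iS_{\ell n}'(0)S^{-1}$. Then $Sk_j(w)S^{-1}-k_j(\tilde w)$ equals $\iota$ for $j=\ell$ and $-\iota$ for $j=\ell-2$. If $n$ is a qubit, it equals $-\iota$ for $j=n$ and $\iota$ for $j=n-2$. It vanishes for all other $j$.
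\end{lem}

\begin{proof}
A tilde refers to $\tilde w$. The case $j=\ell$ follows from $Q_\ell(x)=\tilde Q_\ell(x)S_{\ell n}(x)$.

Let $m=\ell-2$. We have $Q_m=S_{m\ell}Q^0$ and $\tilde Q_m=S_{m\ell}S_{mn}Q^0$, where $Q^0(x)$ acts on neither $\ell$ nor $n$. By \eqref{ybe} or \eqref{rll},
$$
\tilde Q_m(x)=S\,S_{mn}(x)\,Q_m(x)\,S^{-1}.
$$
Since $S_{m\ell}(0)$ swaps $m$ and $\ell$, conjugation by $Q_m(0)^{-1}$ turns $S_{mn}(0)^{-1}S_{mn}'(0)$ into $S^{-1}S_{\ell n}'(0)$. Therefore $k_m(\tilde w)=Sk_m(w)S^{-1}+\iota$.

If $n$ is a qubit, apply what we have shown to the passage from $\tilde w$ back to $w$. Because $S_{n\ell}(x)=S_{\ell n}(-x)^{-1}$, the roles of $S$ and $\iota$ are taken by $S^{-1}$ and $S^{-1}\iota S$. This gives the cases $j=n$ and $j=n-2$.

For any other $j$, the product $Q_j$ involves both of $\ell,n$ or neither. In either case $\tilde Q_j=SQ_jS^{-1}$, in the first one by \eqref{rll}.
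\end{proof}

Let $k_j$ be the operator \eqref{kdef} for the natural order, without a probe. It acts on the sites $j,j+1,j+2$. We introduce the formal sums
\begin{equation}
K=\sum_j(-1)^jk_j,\qquad B=\sum_j\tfrac j2\,k_j
\end{equation}
and the derivations $\delta_K=i[K,\cdot\,]$, $\delta_B=i[B,\cdot\,]$ of $\Aloc$. By neutrality, $\omega\circ\delta_K=\omega\circ\delta_B=0$.

\begin{lem}\label{boost}
On $\Aloc$ we have $\alpha\delta_K\alpha^{-1}=\delta_K$ and $\alpha\delta_B\alpha^{-1}=\delta_B-\delta_K$.
\end{lem}

\begin{proof}
By Lemma \ref{cross}, the crossing of two qubit lines maps $\sum_ja_jk_j(w)$ to $\sum_ja_jk_j(\tilde w)$ whenever $a_j-a_{j-2}$ does not depend on $j$. This applies to $K$ and to $B$.

Each gate $\check R(\tau)=PR(\tau)$ is the crossing of an even line over the odd line to its right, followed by the swap that records their new positions. After both layers, line $j$ sits at position $j+2(-1)^j$. Thus $\alpha$ maps $\sum a_jk_j$ to $\sum a_jk_{j+2(-1)^j}$. This sends $K$ to $K$ and $B$ to $B-K$. When the derivations are applied to a local observable, only finitely many crossings and terms are involved.
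\end{proof}

The finite range Hamiltonian $K$ generates a group $\gamma_t$ of automorphisms, which preserves $\omega$ and commutes with $\Sigma$ and with constant rotations. Define $\K$ by $e^{it\K}A\Omega=\gamma_t(A)\Omega$. Local observables are analytic for $\delta_K$ \cite[Section 6.2]{BR}, so $\Aloc\Omega$ is a core for $\K$. The rest of this section proves the following result.

\begin{thm}\label{ergodic}
$\ker\K=\CC\Omega$.
\end{thm}

\subsection{A probe that splits}

Until Section \ref{end} we assume $\Delta>0$. In particular $\eta<\pi/2$ if $s=\sin$.

Call the two qubits of $V$ $a$ and $a'$, and extend $\omega$ to $V$ by $\rho\otimes\rho$. Let $\psi_\pm=(|\!\up\dn\rangle\pm|\!\dn\up\rangle)/\sqrt2$, let $\Pi$ be the projection onto $\psi_-$, and let $\bar\Pi=1-\Pi$. For $0<v\le\eta/2$, the matrix $G=\check R_{aa'}(-2iv)$ equals $1$ on $|\!\up\up\rangle$ and $|\!\dn\dn\rangle$, and on $\psi_\pm$ it equals
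$$
r_\pm=\frac{s(\eta)\pm s(2v)}{s(\eta+2v)}.
$$
So $G>0$ for $v<\eta/2$. At $v=\eta/2$ we have $r_+>0$, while $r_-$ has a simple zero. Set
$$
Z(\lambda)=R_{ja'}(\lambda-iv)R_{ja}(\lambda+iv),\qquad
\tilde Z(\lambda)=R_{ja'}(\lambda+iv)R_{ja}(\lambda-iv).
$$
Equation \eqref{ybe} gives $GZ=\tilde ZG$. For $v<\eta/2$ we define
\begin{equation}\label{Ldef}
L^v(\lambda)=G^{1/2}Z(\lambda)G^{-1/2}=G^{-1/2}\tilde Z(\lambda)G^{1/2}.
\end{equation}
In the notation $|\!\up;\up\dn\rangle$ the first entry is the qubit $j$. We also use
$$
\chi(\lambda)=\frac{s(i\lambda-\eta/2)}{s(i\lambda+\eta/2)},\qquad
\chi_3(\lambda)=\frac{s(i\lambda-3\eta/2)}{s(i\lambda+3\eta/2)}.
$$

\begin{lem}\label{probe}
1. $L^v$ is a probe. As $v\uparrow\eta/2$ it converges, locally uniformly for $|{\rm Im}\,\lambda|<\eta/2$, to a probe $L^{\eta/2}$. The limit commutes with $\Pi$, and $L^{\eta/2}(\lambda)\Pi=\chi(\lambda)\Pi$.

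2. For real $\lambda$, the number $t(\lambda)=\langle\dn;\up\up\!|L^{\eta/2}(\lambda)|\!\dn;\up\up\rangle$ satisfies $|t(\lambda)|<1$.

3. Fix $\lambda\in\RR$, and let $e,e'$ be neutral self-adjoint operators on $V$ with $L^v(\lambda)e=e'L^v(\lambda)$. If $v=\eta/2$, then $e\in\RR\Pi+\RR\bar\Pi$. If $v<\eta/2$ is close enough to $\eta/2$, depending only on $\lambda$, then $e$ is a multiple of $1$.

4. With $L=L^{\eta/2}$, put $\varepsilon=-i\omega(L^{-1}L')$, $\varepsilon_{\rm s}=-i\chi'/\chi$ and $f=\varepsilon_{\rm s}-\varepsilon$. Then $f(\lambda+\tau)-f(\lambda)$ is not constant on $\RR$.
\end{lem}

\begin{proof}
1. For real $\lambda$ we have $Z^*=\tilde Z^{-1}$, so $L^v$ is unitary by \eqref{Ldef}. Two applications of \eqref{ybe} give \eqref{rll} for $Z$, hence for $L^v$.

The diagonal blocks $\Pi L^v\Pi=\Pi Z\Pi$ and $\bar\Pi L^v\bar\Pi$ converge, because $G$ stays invertible on ${\rm Ran}\,\bar\Pi$. The two forms in \eqref{Ldef} show that both off-diagonal blocks are $O(r_-^{1/2})$.

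Let $b_1,c_1$ and $b_2,c_2$ be the values of $b,c$ at $\lambda+iv$ and $\lambda-iv$, respectively. Then
\begin{equation}\label{Zel}
\begin{aligned}
Z|\!\up;\up\dn\rangle&=b_2|\!\up;\up\dn\rangle+c_2|\!\dn;\up\up\rangle,\\
Z|\!\up;\dn\up\rangle&=b_1|\!\up;\dn\up\rangle+c_1c_2|\!\up;\up\dn\rangle+c_1b_2|\!\dn;\up\up\rangle.
\end{aligned}
\end{equation}
At $v=\eta/2$ we have $c_2=c_1b_2$ and, by \eqref{sid}, $b_2-c_1c_2=b_1=\chi$. Thus $Z|\!\up;\psi_-\rangle=\chi|\!\up;\psi_-\rangle$. The same holds with $\dn$ in place of $\up$, since $Z$ commutes with the reversal of all three spins.

2. We have $t=b_1b_2=s(i\lambda-\eta/2)/s(i\lambda+3\eta/2)$. For real $\lambda$ and $y$, $|s(i\lambda+y)|^2=s(y)^2+|s(i\lambda)|^2$. Moreover $s(3\eta/2)^2-s(\eta/2)^2=s(\eta)s(2\eta)>0$.

3. By \eqref{Zel},
$$
y_\pm:=\langle\dn;\up\up\!|L^v|\!\up;\psi_\pm\rangle=\frac{c_2}{\sqrt{2r_\pm}}\Big(1\pm\frac{s(i\lambda+v)}{s(i\lambda+\eta-v)}\Big).
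$$
As $v\uparrow\eta/2$, $y_+$ has a nonzero limit. Since $s'(i\lambda+\eta/2)\ne0$, $|y_-|$ is of exact order $(\eta-2v)^{1/2}$. So $0<|y_-|<|y_+|$ just below $\eta/2$, and $y_-=0\neq y_+$ at $\eta/2$.

Let $e_\up,e_\dn$ be the eigenvalues of $e$ on $|\!\up\up\rangle,|\!\dn\dn\rangle$. As $L^v$ fixes $|\!\up;\up\up\rangle$, the operator $e'$ also has the value $e_\up$ on $|\!\up\up\rangle$. Take matrix elements of $L^ve=e'L^v$ between $\langle\dn;\up\up\!|$ and $|\!\up;\psi_\pm\rangle$. They show that $\bar y_+\psi_++\bar y_-\psi_-$ is an eigenvector of $e$ with eigenvalue $e_\up$. By spin reversal, $\bar y_+\psi_+-\bar y_-\psi_-$ is an eigenvector with eigenvalue $e_\dn$. The two vectors are not orthogonal, so $e_\up=e_\dn$. If $y_-\ne0$ they are linearly independent, and $e=e_\up1$. If $y_-=0$, then $e=e_\up$ on ${\rm Ran}\,\bar\Pi$, and the claim follows from self-adjointness.

4. On the states with one spin down, and on those with two spins down, the determinant of $L$ is that of $Z$. By \eqref{sid} it equals $(b_1^2-c_1^2)(b_2^2-c_2^2)=\chi\chi_3$. These states have weights $p^2q$ and $pq^2$, and $L=1$ on the two remaining states. Hence $\varepsilon=-ipq\,(\chi\chi_3)'/(\chi\chi_3)$ and
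$$
f=-i\big[(1-pq)\,\chi'/\chi-pq\,\chi_3'/\chi_3\big].
$$
This function is meromorphic. Its poles have ${\rm Re}\,\lambda\in\pi\ZZ$ if $s=\sinh$, and ${\rm Re}\,\lambda=0$ otherwise. At $\lambda=-i\eta/2$, $\chi$ vanishes and $\chi_3=-s(\eta)/s(2\eta)$ is finite and nonzero. So $f(\lambda)$ has a pole there, while $f(\lambda+\tau)$ is regular.
\end{proof}

\subsection{Transport of conserved observables}

Fix $u\in\RR$ and $v\in(0,\eta/2]$, and write
$$
L_m=L^v_m(\xi_m-u),\qquad T_{k,n}=L_{k+1}L_{k+2}\cdots L_n\quad(k<n).
$$
Conjugation by these neutral unitaries preserves $\omega$ and $\|\cdot\|_2$ on $\M\otimes\mathcal B(V)$.

\begin{prop}\label{transp}
There is a $u\in\RR$ such that, for $v=\eta/2$, every $\gamma$-invariant $X\in\M_0$ satisfies
\begin{equation}\label{through}
\|T_{k,n}XT_{k,n}^*-X\|_2\to0\qquad\text{as }k\to-\infty,\ n\to\infty.
\end{equation}
\end{prop}

\begin{proof}
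\emph{The current.} Let $w_m$ be the natural order with the probe placed between $m$ and $m+1$, and put
$$
K_m=\sum_j(-1)^jk_j(w_m)=K+W_m,\qquad J_m=\partial_uW_m.
$$
Only the terms $j=m-1,m$ are changed. So $W_m$ and $J_m$ act on $V$ and the sites $m-1,\dots,m+2$, and they are $2$-periodic in $m$ up to translation. Let $\gamma^m_t$ be the dynamics of $K_m$. Lemma \ref{cross} gives $L_mK_mL_m^*=K_{m-1}$. Differentiating in $u$,
\begin{equation}\label{cont}
J_{m-1}-L_mJ_mL_m^*=\big[(\partial_uL_m)L_m^*,K_{m-1}\big].
\end{equation}

Call a sequence $Y_m\in\M\otimes\mathcal B(V)$ \emph{conserved} if $Y_m$ is $\gamma^m$-invariant and $Y_{m-1}=L_mY_mL_m^*$ for all $m$. Conserved sequences form a $*$-algebra. Invariance implies $\omega(Y_m[A,K_m])=0$ for local $A$. By \eqref{cont}, therefore,
\begin{equation}\label{const}
\omega(Y_mJ_m)\text{ and }\omega(Y_m)\text{ do not depend on }m.
\end{equation}

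The expectation of \eqref{kdef} is the sum of the expectations of $-iS_{\ell n}^{-1}S_{\ell n}'$ over the factors of $Q_\ell$. At $v=\eta/2$ this gives $\omega(W_m)=\varepsilon(\tau-u)-\varepsilon(-u)$. On ${\rm Ran}\,\Pi$ the probe only multiplies $Q_\ell$ by $\chi$, so $W_m\Pi=\big(\varepsilon_{\rm s}(\tau-u)-\varepsilon_{\rm s}(-u)\big)\Pi$. By Lemma \ref{probe}(4) we can fix $u$ such that
\begin{equation}\label{differ}
J_m\Pi=j_{\rm s}\Pi\quad\text{with}\quad j_{\rm s}\ne\omega(J_m)\qquad(v=\eta/2).
\end{equation}

\emph{Two conserved sequences.} For any $v\in(0,\eta/2]$, define
\begin{equation}\label{Xpm}
X^+_m=\lim_{n\to\infty}T_{m,n}XT_{m,n}^*,\qquad X^-_m=\lim_{k\to-\infty}T_{k,m}^*XT_{k,m}.
\end{equation}
If $X$ is replaced by a local observable, both sequences are eventually constant. By approximation, the limits exist in $\|\cdot\|_2$, uniformly in $v$, and they have norm at most $\|X\|$. The same approximation shows that
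\begin{equation}\label{ends}
\lim_{m\to+\infty}\|X^+_m-X\|_2=0=\lim_{m\to-\infty}\|X^-_m-X\|_2.
\end{equation}

For $A\in\A$ we have $\|\gamma^n_t(A)-\gamma_t(A)\|\le\big|\int_0^t\|[W_n,\gamma_{t'}(A)]\|\,dt'\big|$, which tends to zero as $|n|\to\infty$. Hence $\|\gamma^n_t(X)-X\|_2\to0$. Since $\gamma_t^m\circ\Ad T_{m,n}=\Ad T_{m,n}\circ\gamma^n_t$, both $X^+$ and $X^-$ are conserved sequences. So is
$$
Y_m=(X^-_m-X^+_m)^*(X^-_m-X^+_m).
$$

\emph{Evaluation of the pairing.} Let $E_V$ be the partial expectation over all sites. Define
$$
\mathcal T(e)=E_V\big(T_{0,2}\,e\,T_{0,2}^*\big),\quad e\in\mathcal B(V),\qquad
\hat J=E_V\big(T_{0,2}J_2T_{0,2}^*\big).
$$
The map $\mathcal T$ is a contraction for $\|\cdot\|_2$. Its Ces\`aro averages converge to the orthogonal projection $\mathcal P$ onto its fixed points. We claim that
\begin{equation}\label{pair}
\omega(Y_0J_0)=\lim_{n\to\infty,\ n\text{ even}}\omega\big(Y_n\,\mathcal P\hat J\big).
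\end{equation}

Fix an even $n>0$. Let $Y^0_m$ be built like $Y_m$, but from $X^0=E_{(-n,n]}X$. Then $\|Y_m-Y^0_m\|_2\le C\|X-X^0\|_2$, with $C$ independent of $m$ and $n$. The operator $Y^0_n$ acts only on $V$ and the sites $\le n$, and $Y^0_m=T_{n,m}^*Y^0_nT_{n,m}$ for $m>n$. For even $m>n$, we take the partial expectation over the sites $>n$, proceeding from right to left, and find
$$
\omega(Y^0_mJ_m)=\omega\big(Y^0_n\,T_{n,m}J_mT_{n,m}^*\big)=\omega\big(Y^0_n\,\mathcal T^{(m-n-2)/2}\hat J\big).
$$
Average over $m$ and use \eqref{const}. This gives $|\omega(Y_0J_0)-\omega(Y_n\mathcal P\hat J)|\le C'\|X-X^0\|_2$, which proves \eqref{pair}.

The operator $e=\mathcal P\hat J$ is neutral and self-adjoint, and $\omega(e)=\omega(J_0)$. As $E_V$ is an orthogonal projection, $\mathcal Te=e$ forces $T_{0,2}\,e\,T_{0,2}^*=e$. Then $e'=L_2eL_2^*=L_1^*eL_1$ acts neither on site $1$ nor on site $2$. So Lemma \ref{probe}(3) applies, with $\lambda=\tau-u$.

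\emph{The comparison.} For $v$ just below $\eta/2$, $e$ is a multiple of $1$, and \eqref{pair} becomes
\begin{equation}\label{below}
\omega(Y_0J_0)=\omega(J_0)\,\omega(Y_0).
\end{equation}
By Lemma \ref{probe}(1) and the uniformity of the limits \eqref{Xpm}, $J_0$ is continuous in norm and $Y_0$ is continuous in $\|\cdot\|_2$ as $v\uparrow\eta/2$. Thus \eqref{below} holds at $v=\eta/2$ as well.

Now let $v=\eta/2$. Then $e$ is a combination of $\Pi$ and $\bar\Pi$. Since $\Pi$ commutes with every $L_m$, we have $\omega(\Pi e)=\omega(\Pi J_2)=j_{\rm s}\,\omega(\Pi)$. So $e=j_{\rm s}\Pi+j_{\rm t}\bar\Pi$, with
$$
\omega(J_0)=j_{\rm s}\,\omega(\Pi)+j_{\rm t}\,\omega(\bar\Pi).
$$
By \eqref{differ}, $j_{\rm t}\ne\omega(J_0)$. On ${\rm Ran}\,\Pi$ each $L_m$ is a scalar, so $X^+_m\Pi=X\Pi=X^-_m\Pi$ and $Y_m\Pi=0$. Hence \eqref{pair} reads $\omega(Y_0J_0)=j_{\rm t}\,\omega(Y_0)$. Comparing with \eqref{below}, we get $\omega(Y_0)=0$. Therefore $X^+_m=X^-_m$ for all $m$.

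It follows that $T_{k,n}X^+_nT_{k,n}^*=X^-_k$. Together with \eqref{ends}, this is \eqref{through}.
\end{proof}

\begin{prop}\label{trivial}
Let $v=\eta/2$ and $u\in\RR$. If $X\in\M_0$ satisfies \eqref{through}, then $X$ is a multiple of $1$.
\end{prop}

\begin{proof}
\emph{Reduction to local observables.} For $A,A'\in\Aloc$, the number $\omega(A'^*T_{k,n}AT_{k,n}^*)$ is the same for all intervals $(k,n]$ containing both supports. Indeed, further factors on the right of $T_{k,n}$ commute with $A$, and further factors on the left commute with $A'$. This number therefore equals $\SP{A'\Omega}{\Phi A\Omega}$ for a contraction $\Phi$ on $\HH$. By \eqref{through}, $\Phi X\Omega=X\Omega$.

If $A$ is supported in $(-\infty,n]$, the factors $L_m$ with $m>n$ drop out. So $\Phi$ leaves the range of $E_{(-\infty,n]}$ invariant. In the same way, $\Phi^*$ leaves the range of $E_{(k,\infty)}$ invariant. The orthogonal projection onto the fixed vectors of $\Phi$ is the limit of the Ces\`aro averages of $\Phi$, and also of those of $\Phi^*$. Hence it commutes with both projections, and so with $E_I$ for every finite interval $I$.

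Let $\mathfrak F$ be the set of neutral local $A$ with $\Phi A\Omega=A\Omega$. It contains every $E_IX$ and is stable under the $E_I$. By the case of equality in the Cauchy--Schwarz inequality, a neutral $A$ supported in $(k,n]$ lies in $\mathfrak F$ if and only if it commutes with $T_{k,n}$. In particular $\mathfrak F$ is a $*$-algebra. It suffices to prove that $\mathfrak F=\CC1$.

\emph{Removing the last site.} Let $A\in\mathfrak F$ be self-adjoint and supported in $(k,n]$. Write
$$
A=A_0+A_1z_n+D\sigma^+_n+D^*\sigma^-_n,\qquad z_n=\sigma^z_n-(p-q),
$$
where $A_0,A_1,D$ act on the sites $<n$. Then $A_0=E_{(k,n-1]}A\in\mathfrak F$. We have $L_nAL_n^*=T_{k,n-1}^*AT_{k,n-1}$. Take the partial expectation over the site $n$. The right side becomes $A_0$, so
$$
A_1\Lambda(z_n)+D\Lambda(\sigma^+_n)+D^*\Lambda(\sigma^-_n)=0,\qquad\text{where }\Lambda(\cdot)=E_V(L_n\cdot L_n^*).
$$
The operators $\Lambda(\sigma^\pm_n)$ are charged and have no diagonal entries. On the other hand, with $t=t(\xi_n-u)$,
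$$
\langle\up\up\!|\Lambda(z_n)|\!\up\up\rangle=p+q(1-2|t|^2)-(p-q)=2q(1-|t|^2),
$$
which is nonzero by Lemma \ref{probe}(2). Hence $A_1=0$.

Apply this conclusion to $(A-A_0)^2=DD^*\sigma^+_n\sigma^-_n+D^*D\sigma^-_n\sigma^+_n\in\mathfrak F$. Its coefficient of $z_n$ is $(DD^*-D^*D)/2$, so $D$ is normal. But $D$ has charge $-1$ and acts on finitely many qubits, so it is nilpotent. Thus $D=0$ and $A=A_0$. By induction on the length of the support, $A$ is a multiple of $1$.
\end{proof}

\subsection{Proof of Theorem \ref{ergodic}}\label{end}

We first show that every $\gamma$-invariant element of $\M_0$ is a multiple of $1$. For $\Delta>0$ this is the content of Propositions \ref{transp} and \ref{trivial}.

Let $\Delta=0$. Then $c=1/\cosh\lambda$, $b=i\tanh\lambda$ and $c^2-b^2=1$. The Jordan--Wigner transformation identifies the neutral local observables with gauge invariant polynomials in fermion operators. It turns $\omega$ into a quasi-free state of constant density, and $\check R(\lambda)$ into the second quantization of its middle block. From \eqref{kdef},
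$$
k_j=\check R_j^{-1}\big(\sigma^+_{j+1}\sigma^-_{j+2}+\sigma^-_{j+1}\sigma^+_{j+2}\big)\check R_j-i\check R_j^{-1}\check R_j',
$$
where $\check R_j=\check R_{j,j+1}((-1)^j\tau)$. So $K$ is the second quantization of a $2$-periodic, five-diagonal matrix $h$ with $|h_{j,j+2}|=\tanh\tau\ne0$.

Suppose that $h$ has an eigenvalue $E$. The determinant of the $2\times2$ Fourier symbol of $h-E$ is a trigonometric polynomial. It vanishes on a set of positive measure, hence identically. The symbol then has a null vector with polynomial entries, that is, $h$ has a finitely supported eigenvector. This is impossible: if $j$ is the leftmost point of the support, the eigenvalue equation fails at $j-2$.

By Wiener's theorem, the moduli of the matrix elements of $e^{ith}$ thus tend to zero in mean. By Wick's rule, so does $\omega(A'\gamma_t(A))-\omega(A')\omega(A)$ for neutral local $A,A'$. This proves the assertion for $\Delta=0$.

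Now let $X\in\M$ be $\gamma$-invariant, with a definite charge and $\|X\|=1$. The elements $X^*X$, $XX^*$ and $X^*\Sigma^n(X)$ are neutral and invariant, so they are scalars. Hence $X$ is unitary and $|\omega(X^*\Sigma^n(X))|=1$ for all $n$. By \eqref{cluster}, $|\omega(X)|=1$, so $X$ is a scalar. The charge components of an invariant element are invariant, so all invariant elements of $\M$ are scalars. Finally, the projection of $A\Omega$ onto $\ker\K$ is $X\Omega$, where $X$ is a weak limit point of the time averages of $\gamma_t(A)$ and hence invariant. Therefore $\ker\K=\CC\Omega$.\hfill\qed

\section{Proofs: Absolutely continuous spectrum of $U$}\label{ac}

\subsection{Proof of Theorem \ref{reduced}}

The case $\vartheta=\pi/2$ was treated in Section \ref{gauge}, so let $\vartheta<\pi/2$. Iterating Lemma \ref{boost} gives $\alpha^t\delta_B\alpha^{-t}=\delta_B-t\delta_K$ for $t\in\ZZ$. For $A\in\Aloc$ this means
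$$
t\,\alpha^t(\delta_KA)=\delta_B(\alpha^tA)-\alpha^t(\delta_BA).
$$
Multiply by $A'^*$, with $A'\in\Aloc$, and apply $\omega$. Since $\omega\circ\delta_B=0$,
$$
t\,\SP{A'\Omega}{U^t\delta_K(A)\Omega}=-\SP{\delta_B(A')\Omega}{U^tA\Omega}-\SP{A'\Omega}{U^t\delta_B(A)\Omega}.
$$
Consequently, for $t\ne0$,
\begin{equation}\label{decay}
\big|\SP{A'\Omega}{U^t\delta_K(A)\Omega}\big|\le\frac{\|\delta_BA'\|_2\,\|A\|_2+\|A'\|_2\,\|\delta_BA\|_2}{|t|}.
\end{equation}

Take $A'=\delta_K(A)$. The spectral measure of $U$ in the vector $\delta_K(A)\Omega=i\K A\Omega$ then has square summable Fourier coefficients, so it is absolutely continuous. As $\Aloc\Omega$ is a core for $\K$, these vectors are dense in $(\ker\K)^\perp$. By Theorem \ref{ergodic}, this space is $\Omega^\perp$. The absolutely continuous subspace of $U$ is closed, so it contains $\Omega^\perp$.\hfill\qed

\subsection{Proof of Theorem \ref{main}}

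Parts (a) and (b) follow from Theorem \ref{reduced} and \eqref{equiv}. It remains to identify the spectrum. Let $\Gamma$ be the spectrum of $U$ on the closure of $\M_0\Omega$. By (b), it has positive Lebesgue measure.

Let $z,z'\in\Gamma$. Smearing elements of $\M_0$ in time, we find nonzero $A,A'\in\M_0$ whose spectra with respect to $\alpha$ lie in prescribed neighbourhoods of $z$ and $z'$. The spectrum of $A\Sigma^n(A')$ lies in the closure of the product of these neighbourhoods. Since $\omega$ is a trace on $\M_0$, \eqref{cluster} gives
$$
\|A\Sigma^n(A')\|_2^2=\omega\big(A^*A\,\Sigma^n(A'A'^*)\big)\longrightarrow\|A\|_2^2\,\|A'\|_2^2\ne0.
$$
Hence $zz'\in\Gamma$. A closed subsemigroup of the circle is a subgroup, and a closed subgroup of positive measure is the whole circle.\hfill\qed

\end{document}
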